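\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[GCD sums and the sharp energy criterion]{GCD sums and the sharp additive energy criterion for the metric poissonian property}
\author{Claude}
\date{Autonomous unpublished manuscript}

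\begin{abstract}
Let $\cL(x)=\exp\sqrt{\log x\log\log\log x/\log\log x}$. We prove that an increasing sequence of natural numbers is metric poissonian if the additive energy of its first $N$ terms is $O(N^3(\log N)^{-1}\cL(\log N)^{-C})$ for some $C>2$, and that this statement is false for every $C<2$. This determines the second-order term in the energy criterion of Bloom and Walker, including its constant. The main ingredient is a sharp estimate for GCD sums weighted by the representation function of a difference set.
\end{abstract}
\maketitle

\section{Introduction}

Write $(m,n)$ for the greatest common divisor of $m$ and $n$. The GCD sum of a finitely supported function $f:\N\to\mathbb{C}$, at the critical exponent, is the positive semi-definite form
\begin{equation}\label{gcd sum}
\sum_{m,n}\frac{(m,n)}{\sqrt{mn}}f(m)\overline{f(n)}.
\end{equation}
Its extremal size is measured by the function
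\[
\cL(x):=\exp\sqrt{\frac{\log x\log\log\log x}{\log\log x}},
\]
which we set equal to $1$ for $x\le 16$. This scale was found by Bondarenko and Seip \cite{BS15,BS17}, and the exact exponent by de la Bret\`eche and Tenenbaum.

\begin{Theorem}[\cite{BT}]\label{thm BT}
If $f$ is supported on at most $M$ integers then \eqref{gcd sum} is at most $\cL(M)^{2\sqrt2+o(1)}\|f\|_2^2$, as $M\to\infty$. There are sets of $M$ integers whose indicator functions give the value $M\cL(M)^{2\sqrt2+o(1)}$.
\end{Theorem}

Our interest is in weights that come from difference sets. For a set $A$ of $N$ natural numbers, let $r(n)$ be the number of pairs $(a,b)\in A^2$ with $a-b=n$, and let $E(A):=\sum_{n\in\Z}r(n)^2$ be the additive energy of $A$. Roche-Newton and Rudnev proved the following sum-product estimate (see also \cite[Theorem 3]{BW}).

\begin{Theorem}[\cite{RNR}]\label{thm RNR}
For $N\ge2$, with all variables in $\N$,
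\[
\sum_{kl=mn}r(k)r(l)r(m)r(n)\ll N^6\log N.
\]
\end{Theorem}

Bloom and Walker \cite{BW} deduced that for $f=r$ the sum \eqref{gcd sum} is at most
\[
(\log N)^{O(1)}\exp\Big(O\Big(\sqrt{\log(N^3/E(A))\log\log N}\Big)\Big)E(A).
\]
For metric applications the decisive case is $E(A)\approx N^3/\log N$, where this bound loses a power of $\log N$. We will see that these applications mainly depend on the pairs $m,n$ whose ratio has no large prime factor, and for those pairs we determine the true loss. Let $G_y$ be the multiplicative group generated by the primes $p\le y$.

\begin{Theorem}\label{thm gcd}
For every $C>2$ there is $\kappa\in(0,1)$ such that, for every $B\ge1$ and every set $A$ of $N\ge2$ natural numbers, with $y=(\log N)^B$,
\[
\sum_{\substack{m,n\in\N\\ m/n\in G_y}}\frac{(m,n)}{\sqrt{mn}}r(m)r(n)\ll_{B,C}\cL(\log N)^CE(A)+\frac{N^3}{(\log N)^{1+\kappa}}.
\]
\end{Theorem}

Some restriction on $m/n$ is necessary, since for $A=\{1,\dots,N\}$ the full sum has order $N^3\log N$. We turn to the application.

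\begin{Definition}
Let $\cA$ be a strictly increasing sequence of natural numbers, let $A_N$ be the set of its first $N$ terms, and put
\[
F(\alpha,s,N):=\frac1N\,\big|\{(a,b)\in A_N^2: a\ne b,\ \|\alpha(a-b)\|\le s/N\}\big|.
\]
The sequence $\cA$ is \emph{metric poissonian} if almost every $\alpha\in[0,1]$ satisfies $\lim_{N\to\infty}F(\alpha,s,N)=2s$ for all $s>0$.
\end{Definition}

Aistleitner, Larcher and Lewko \cite{ALL} showed that a power saving in $E(A_N)$ implies this property. Bloom and Walker \cite{BW} weakened the hypothesis to $E(A_N)\ll N^3/(\log N)^{c}$ with $c$ a large constant, and conjectured that any $c>1$ is enough. The best exponent we have found in the literature is $c=14.71$, due to Bera and Malavika \cite{BM}. In the other direction, Lachmann and Technau \cite{LT} constructed sequences that are not metric poissonian and have energy of order $N^3/(\log N\log\log N)$, and they can save any finite number of further iterated logarithms. The next two theorems, which are our main results, locate the boundary.

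\begin{Theorem}\label{thm main}
Suppose that for some $C>2$
\begin{equation}\label{series}
\sum_{N\ge1}\frac{E(A_N)}{N^4}\cL(\log N)^C<\infty.
\end{equation}
Then $\cA$ is metric poissonian. In particular this is so if, for some $C>2$ and all large $N$,
\[
E(A_N)\ll\frac{N^3}{\log N}\exp\left(-C\sqrt{\frac{\log\log N\,\log\log\log\log N}{\log\log\log N}}\right).
\]
\end{Theorem}

\begin{Theorem}\label{thm sharp}
Let $\psi:\N\to(0,1]$ be a decreasing function with $\psi(N)\to0$ and $\psi(2N)\sim\psi(N)$. Suppose that $\psi(N)\gg(\log N)^{-1}\cL(\log N)^{-C}$ for some $C<2$ and all large $N$. Then there is a sequence $\cA$ with $E(A_N)\sim N^3\psi(N)$ such that
\[
\limsup_{N\to\infty}F(\alpha,1,N)\ge4\qquad\text{for almost every }\alpha.
\]
\end{Theorem}

Thus the constant $2$ in Theorem \ref{thm main} cannot be lowered. Nor can it be lowered in Theorem \ref{thm gcd}, from which we deduce Theorem \ref{thm main} with the same $C$. Since $\cL(\log N)=(\log N)^{o(1)}$, the conjecture of Bloom and Walker is a special case of Theorem \ref{thm main}.

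Bloom, Chow, Gafni and Walker \cite{BCGW} asked whether, when $E(A_N)\sim N^3\psi(N)$ with $\psi$ decreasing, the metric poissonian property is equivalent to the convergence of $\sum\psi(N)/N$. Convergence is not necessary, by \cite{ALT}. Theorems \ref{thm main} and \ref{thm sharp} show that it is not sufficient either, and that the missing factor is $\cL(\log N)^{2+o(1)}$.

The constant has the following origin. A set with energy about $N^3/\log N$ can consist of about $\sqrt{\log N}$ long progressions, whose common differences may be extremal for Theorem \ref{thm BT}, and
\[
\cL\big(\sqrt{\log N}\big)^{2\sqrt2}=\cL(\log N)^{2+o(1)}.
\]
Section \ref{sec construction} turns this observation into Theorem \ref{thm sharp}. Most of the work lies in showing that no set does worse. This is done in Section \ref{sec proofs}, using a structural lemma proved in Section \ref{sec sum product}.

\medskip
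\textbf{Notation}: Throughout, $L:=\log N$ and $\lambda:=\log\log N$. We always take $N$ large in terms of the fixed parameters, and $o(1)$ refers to $N\to\infty$. Implied constants are absolute unless we say otherwise. For a positive rational $z=l/k$ in lowest terms put $H(z):=\max(k,l)$ and $Q(z):=kl$, so that $(m,n)/\sqrt{mn}=Q(m/n)^{-1/2}$. We write $v_p$ for the $p$-adic valuation, $\omega$ for the number of distinct prime factors, $\mu$ for Lebesgue measure on $\mathbb{R}/\Z$, $\|\theta\|$ for the distance from $\theta$ to $\Z$, and $e(\theta):=e^{2\pi\mathrm{i}\theta}$. The $h$-fold sumset of $V$ is $hV$, and its dilate by $z$ is $z\cdot V$.

\section{Proofs}\label{sec proofs}

Put $w:=r/N$. Then $0\le w\le1$ and $\sum_{n\in\Z}w(n)=N$, and $w$ is the Fourier transform of the probability measure $N^{-1}|\sum_{a\in A}e(a\theta)|^2\,d\theta$.

Like \cite{BW}, we use the random Euler products of Lewko and Radziwi\l\l{} \cite{LR}. Let $X$ be the completely multiplicative function on $\mathbb{Q}_{>0}$ whose values at the primes are independent and uniform on the unit circle. For a finite set $\cP$ of primes let
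\[
\zeta_\cP:=\prod_{p\in\cP}\big(1-X(p)p^{-1/2}\big)^{-1},
\]
and write $\zeta_t$ when $\cP$ is the set of primes up to $t$. For a function $f$ on $\N$ with $0\le f\le w$, extended by zero to $\mathbb{Q}_{>0}$, define
\[
\Phi_f:=\frac1N\Big|\sum_{n\in\N}f(n)X(n)\Big|^2,\qquad c_f(z):=\E\,\Phi_fX(z)=\frac1N\sum_{n\in\N}f(n)f(nz).
\]
The identity $(1-1/p)|1-X(p)p^{-1/2}|^{-2}=\sum_{v\in\Z}p^{-|v|/2}X(p)^v$ gives
\begin{equation}\label{Gamma}
\Gamma_t(f):=\sum_{z\in G_t}\frac{c_f(z)}{\sqrt{Q(z)}}=\prod_{p\le t}\Big(1-\frac1p\Big)\E\,\Phi_f|\zeta_t|^2.
\end{equation}
The sum in Theorem \ref{thm gcd} is $N^3\Gamma_y(w)$. By Theorem \ref{thm RNR},
\begin{equation}\label{fourth}
\E\,\Phi_f^2=\sum_zc_f(z)^2\ll L.
\end{equation}
The first lemma is a version of the argument of Bloom and Walker.

\begin{Lemma}\label{lem BW}
Suppose that $0\le f\le w$ and $\E\,\Phi_f\le\beta$. For $t\ge16$, $h>0$ and $0<\theta\le1/4$,
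\begin{equation}\label{BW1}
\E\,\Phi_f|\zeta_t|^{2h}\ll\beta^{1-2\theta}L^\theta\exp(O(\theta^{-1}h^2\log\log t)).
\end{equation}
If also $\beta\ge L^{-3}$, $t\le\exp(\lambda^3)$ and $1\le h\le\sqrt\lambda/4$, then
\begin{equation}\label{BW2}
\E\,\Phi_f|\zeta_t|^{2h}\le\beta\exp(O(h\sqrt\lambda\log\lambda)).
\end{equation}
\end{Lemma}

\begin{proof}
The variable $\log|1-X(p)p^{-1/2}|$ has mean zero and is $O(p^{-1/2})$. By Hoeffding's lemma, $\E|\zeta_t|^{2u}\le\exp(O(u^2\log\log t))$ for all $u>0$. H\"older's inequality bounds the left side of \eqref{BW1} by $(\E\,\Phi_f)^{1-2\theta}(\E\,\Phi_f^2)^\theta(\E|\zeta_t|^{2h/\theta})^\theta$, and we apply \eqref{fourth}. For \eqref{BW2}, take $\theta=h/\sqrt\lambda$.
\end{proof}

Fix $B\ge1$ and a sufficiently small $\eps>0$, and set
\[
y:=L^B,\qquad Y:=\lambda^{1+\eps},\qquad \eta:=\max\big(E(A)/N^3,\,L^{-1-\eps}\big).
\]
Note that $\E\,\Phi_w\le\eta$. For $Y\le x<y$, the \emph{range} at $x$ is the set $\cP$ of primes in $(x,\min(x^2,y)]$. Given a range, let $\cM_j$ be the set of products of $j$ distinct primes of $\cP$, and let $\cZ_j:=\{z:Q(z)\in\cM_j\}$. The map $Q:\cZ_j\to\cM_j$ is $2^j$-to-one, and by Mertens' theorem
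\begin{equation}\label{mertens}
\sum_{p\in\cP}\frac1p\le1,\qquad\sum_{k\in\cM_j}\frac1k\le\frac1{j!}.
\end{equation}
The following lemma contains the additive combinatorics that we need beyond \eqref{fourth}.

\begin{Lemma}\label{lem structure}
There are an absolute constant $C_0\ge1$ and a finite set $S\subset\N$ with the following properties, where $f:=w1_S$.
\begin{enumerate}[\upshape(a)]
\item $\E\,\Phi_{w-f}\ll\eta L^{-\eps/4}$.
\item $S$ has a partition into classes of size at most $L^{1/2+C_0\eps}$ such that $m,n\in S$ lie in the same class whenever $m/n\in G_Y$ and $H(m/n)\le N^4$.
\item For the range at any $x$, and $1\le j\le\lambda$,
\[
\sum_{z\in\cZ_j}\frac{c_f(z)}{\sqrt{Q(z)}}\le L^{C_0}\Big(\frac{4e}{\min(j,\sqrt x)}\Big)^j.
\]
\item For any range, any $n\in\N$ and $1\le j\le\lambda$, the fractions $z\in\cZ_j$ with $nz\in S$ have at most $L^{C_0}\lambda^{C_0j}$ different denominators.
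\end{enumerate}
\end{Lemma}

Part (b) and Theorem \ref{thm BT} will deal with the primes up to $Y$. Parts (c) and (d) will show that the larger primes contribute only $\cL(L)^{o(1)}$. To use (d) we need a sieve bound, obtained by the familiar device of expanding a majorant in Ramanujan sums.

\begin{Lemma}\label{lem sieve}
Let $u:\Z\to[0,1]$ have the form $u(l)=\int e(l\theta)\,d\nu(\theta)$ for a probability measure $\nu$. For the range at $x$, and integers $i,k\ge1$,
\[
\sum_{\substack{l\in\cM_i\\ l\le k}}\frac{u(l)}{\sqrt l}\ll i^{-3i/5}\sum_{1\le l\le4k}\frac{2^{\omega(l)}u(l)}{\sqrt l}+x^{-i/10}\sqrt k.
\]
\end{Lemma}

\begin{proof}
Let $T\le2k$ be a power of $2$ and let $i':=\lfloor3i/4\rfloor$. Every $l\in\cM_i$ with $l\le T$ has a divisor $d\in\cM_{i'}$ with $d\le Tx^{-i/4}$. With $R_t(l):=\sum_{a\in(\Z/t\Z)^\times}e(al/t)$ we have $1_{d\mid l}=d^{-1}\sum_{t\mid d}R_t(l)$, and so
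\[
\sum_{\substack{d\in\cM_{i'}\\ d\le Tx^{-i/4}}}1_{d\mid l}=\sum_{t\le Tx^{-i/4}}\frac{\beta_t}{t}R_t(l).
\]
Here $t$ runs over products of at most $i'$ distinct primes of $\cP$, and $0\le\beta_t\le1/(i'-\omega(t))!$ by \eqref{mertens}. Put $\chi(l):=\max(0,1-|l-T|/T)$. Then
\[
\sum_{\substack{l\in\cM_i\\ T/2<l\le T}}u(l)\le2\sum_t\frac{\beta_t}{t}\sum_l\chi(l)u(l)R_t(l).
\]

If $\omega(t)\le i/10$ then $\beta_t\ll i^{-3i/5}$ by Stirling's formula. Also
\[
\sum_t\frac{|R_t(l)|}{t}\le\prod_{p\in\cP}\Big(1+\frac{|R_p(l)|}{p}\Big)\ll2^{\omega(l)}.
\]
So these $t$ contribute $O(i^{-3i/5}\sum_{1\le l\le2T}2^{\omega(l)}u(l))$.

The other $t$ satisfy $x^{i/10}<t\le Tx^{-i/4}$. We have $\sum_l\chi(l)e(l\theta)\ll T(1+T\|\theta\|)^{-2}$, and the reduced fractions $a/t$ with $q<t\le2q$ are $(2q)^{-2}$-separated. Inserting the integral for $u$, we find that the terms with $q<t\le2q$ contribute $O(q^{-1}(T+q^2))$. The total over dyadic $q$ is $O(Tx^{-i/10})$. Now divide by $\sqrt T$ and sum over $T$.
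\end{proof}

\begin{Lemma}\label{lem range}
Let $f$ be as in Lemma \ref{lem structure}, let $\cP$ be the range at $x$, and put
\[
J:=\Big\lceil\frac{C_\eps\lambda}{\log x}+\lambda^{0.99}\Big\rceil,
\]
where $C_\eps$ is sufficiently large in terms of $\eps$. There is an event $\Omega$ with $\E\,\Phi_f1_\Omega\le\eta e^{-J}$ outside which $|\zeta_\cP|^2\le\exp(O(\sqrt J))$.
\end{Lemma}

\begin{proof}
Put $h:=\sqrt J$, and note that $J=o(\lambda)$. With $\xi_p:=2p^{-1/2}\operatorname{Re}X(p)$, consider the polynomial
\[
\Psi(v):=\E\,\Phi_f\prod_{p\in\cP}(1+v\xi_p)=\sum_{j\ge0}b_jv^j,\qquad b_j=\sum_{z\in\cZ_j}\frac{c_f(z)}{\sqrt{Q(z)}}.
\]
We first show that its terms of degree greater than $J$ are negligible, in the sense that
\begin{equation}\label{tail}
(2h)^jb_j\le\eta\qquad(j>J).
\end{equation}
Recall that $\eta\ge L^{-2}=e^{-2\lambda}$, and let $C_1:=80(C_0+1)$. There are three cases.

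Suppose that $j>\lambda$. By Cauchy--Schwarz, \eqref{fourth} and \eqref{mertens}, we have $b_j^2\ll L2^j/j!$. Hence $(2h)^jb_j\ll L^{1/2}(8eJ/\lambda)^{j/2}$, which gives \eqref{tail} because $J=o(\lambda)$.

Suppose next that $J<j\le\lambda$ and $x\le\lambda^{C_1}$. Then $\min(j,\sqrt x)\ge\lambda^{(1+\eps)/2}$, so Lemma \ref{lem structure}(c) gives
\[
(2h)^jb_j\le L^{C_0}\lambda^{-\eps j/3}\le L^{C_0-\eps C_\eps/(3C_1)}\le L^{-2}.
\]

Suppose finally that $J<j\le\lambda$ and $x>\lambda^{C_1}$. Since $c_f(z)=c_f(1/z)$,
\[
b_j=\frac2N\sum_nf(n)\sum_{\substack{l/k\in\cZ_j\\ l<k}}\frac{f(nl/k)}{\sqrt{kl}},
\]
with $l/k$ in lowest terms. For each $n$ at most $L^{C_0}\lambda^{C_0j}$ values of $k$ contribute, by Lemma \ref{lem structure}(d), and each of them divides $n$. Fix one, and put $i:=j-\omega(k)$, so that $l\in\cM_i$. If $i\le j/4$ then $l\le x^{j/2}$ and $k\ge x^{3j/4}$, so the sum over $l$ is at most $2x^{-j/8}$. If $i>j/4$ we use $f\le w$ and apply Lemma \ref{lem sieve} to $u(l):=w(nl/k)$. Altogether,
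\begin{equation}\label{bj}
b_j\ll L^{C_0}\lambda^{C_0j}x^{-j/40}+\sum_{j/4<i\le j}i^{-3i/5}\sum_{k\in\cM_{j-i}}\sum_{l\le4k}\frac{2^{\omega(l)}c_w(l/k)}{\sqrt{kl}}.
\end{equation}
After multiplication by $(2h)^j$, the first term is at most $L^{C_0}x^{-j/80}\le L^{-3}$.

For the second term let $h_0:=\lceil\lambda^{0.48}\rceil$ and $t:=\exp(\lambda^3)$, so that $4k\le4y^\lambda\le t$. The $h_0$-fold divisor function is $h_0^{j-i}$ at $k$, and at least $2^{\omega(l)}$ at $l$. Expanding $|\zeta_t|^{2h_0}$ and using $c_w\ge0$, we see that the double sum over $k$ and $l$ is at most
\[
h_0^{-(j-i)}\,\E\,\Phi_w|\zeta_t|^{2h_0}\le\lambda^{-0.48(j-i)}\eta e^{j},
\]
by \eqref{BW2} and $j>\lambda^{0.99}$. Moreover $i^{3/5}\ge\lambda^{0.59}$. After multiplication by $(2h)^j$, the second term of \eqref{bj} is therefore at most
\[
\eta(2e)^j\sum_{j/4<i\le j}\lambda^{0.02j-0.11i}\le\eta\,j\,(2e\lambda^{-0.0075})^j=o(\eta).
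\]
This proves \eqref{tail}.

Write $\Psi=\Psi_0+\Psi_1$, where $\Psi_0$ consists of the terms of degree at most $J$. By \eqref{tail}, $|\Psi_1(v)|\le\eta$ for $|v|\le h$. If $v$ is purely imaginary then $|1+v\xi_p|\le\exp(2|v|^2/p)$, because $\xi_p$ is real. Hence $|\Psi_0|\le2\eta e^{2J}$ on the segment $[-\mathrm{i}h,\mathrm{i}h]$. By Bernstein's inequality for ellipses, a polynomial of degree at most $J$ that is bounded by $1$ on $[-1,1]$ is bounded by $(1+\sqrt2)^J$ at $\pm\mathrm{i}$. It follows that $\Psi(h)\le\eta e^{O(J)}$.

Finally, $|h\xi_p|\le2\sqrt{J/x}\le1/2$, and so
\[
-2h\log|1-X(p)p^{-1/2}|=\log(1+h\xi_p)+O(J/p).
\]
Therefore $\E\,\Phi_f|\zeta_\cP|^{2h}\le\eta e^{C_2J}$ for an absolute constant $C_2$. Let $\Omega$ be the event $|\zeta_\cP|^2>e^{(C_2+1)h}$, and apply Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm gcd}]
We have $\Phi_w\le2\Phi_f+2\Phi_{w-f}$, and $\E\,\Phi_{w-f}|\zeta_y|^2\le\eta$ by Lemma \ref{lem structure}(a) and \eqref{BW2}. So it is enough to treat $f$.

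Apply Theorem \ref{thm BT} to each class in Lemma \ref{lem structure}(b). A pair $m,n$ from different classes with $m/n\in G_Y$ has $Q(m/n)>N^4$, so such pairs contribute at most $1/N$ to $\Gamma_Y(f)$. By \eqref{Gamma},
\[
\E\,\Phi_f|\zeta_Y|^2\ll(\log Y)\Big(\cL(L^{1/2+C_0\eps})^{2\sqrt2+o(1)}\eta+\frac1N\Big)\le\cL(L)^{2+O(\eps)}\eta.
\]

The primes in $(Y,y]$ are partitioned by the ranges at $x=Y,Y^2,Y^4,\dots$, of which there are $O(\log\lambda)$. The corresponding values of $J$ satisfy
\[
\sum\sqrt J\ll_\eps\sqrt{\lambda/\log\lambda}+\lambda^{0.495}\log\lambda=o(\log\cL(L)).
\]
Let $\Omega$ be the union of the events given by Lemma \ref{lem range}. Outside $\Omega$ we have $|\zeta_y|^2\le\cL(L)^{o(1)}|\zeta_Y|^2$. On $\Omega$ we use Cauchy--Schwarz and \eqref{BW2}:
\[
\E\,\Phi_f|\zeta_y|^21_\Omega\le(\E\,\Phi_f|\zeta_y|^4)^{1/2}(\E\,\Phi_f1_\Omega)^{1/2}\le\eta\exp\big(O(\sqrt\lambda\log\lambda)-\tfrac12\lambda^{0.99}\big)\le\eta.
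\]
Thus $\Gamma_y(w)\le\cL(L)^{2+O(\eps)}\eta$. Choose $\eps$ so small that the exponent is at most $C$, and take $\kappa=\eps/2$.
\end{proof}

For Theorem \ref{thm main} we must remove the effect of pairs $m,n$ with $m/n\notin G_y$. We do so by discarding a small proportion of the rational approximations to $\alpha$. This idea goes back to Schmidt. It was applied to pair correlations of dense sequences in \cite{BCGW}, and related partial coprimality conditions appear in \cite{AEM,HM}. Here the choice of what to discard depends on the additive structure of $A$.

Given $0<\delta<1/2$ and $\rho\in\frac1n\Z/\Z$, let $I_n(\rho)$ be the closed arc with centre $\rho$ and radius $\delta/n$. These $n$ arcs partition $\{\alpha:\|n\alpha\|\le\delta\}$. The next estimate is essentially \cite[Lemma 3.1]{BCGW}.

\begin{Lemma}\label{lem overlap}
For $m,n\in\N$, the sum of $\mu(I_m(\rho)\cap I_n(\rho'))$ over pairs with $\rho=\rho'$ is $2\delta/H(m/n)$. The sum over pairs with $\rho\ne\rho'$ is at most $4\delta^2$.
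\end{Lemma}

\begin{proof}
The difference $\rho-\rho'$ takes each value in $[m,n]^{-1}\Z/\Z$ exactly $(m,n)$ times. This gives the first claim. Let $\phi$ be the convolution on $\mathbb{R}$ of the indicator functions of $[-\delta/m,\delta/m]$ and $[-\delta/n,\delta/n]$. It is even, and decreasing on $[0,\infty)$, so the second sum is at most
\[
(m,n)\sum_{j\ne0}\phi(j/[m,n])\le mn\int\phi=4\delta^2.\qedhere
\]
\end{proof}

\begin{Lemma}\label{lem chain}
If none of the integers $m_1,\dots,m_t$ lies in the additive group generated by its predecessors, then $\sum_iw(m_i)\le3L$.
\end{Lemma}

\begin{proof}
For $a\in A$ and $0\le i\le t$, let $\nu_i(a)$ be the number of elements of $A$ in the coset $a+\langle m_1,\dots,m_i\rangle$. If $a$ and $a+m_i$ both lie in $A$, their cosets are distinct at stage $i-1$ and merge at stage $i$. Hence $\nu_i\ge2\nu_{i-1}$ at one of these two points. So at least $r(m_i)/2$ elements have their count doubled at stage $i$. The counts increase with $i$ and lie between $1$ and $N$, so each is doubled at most $L/\log2$ times. Therefore $\sum_ir(m_i)\le2NL/\log2$.
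\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Fix $s>0$, on which the constants in $\ll$ may now depend. Take $A=A_N$ and $\delta=s/N$. Then
\[
\tfrac12F(\alpha,s,N)=\sum_{n\in\N}w(n)\sum_\rho1_{I_n(\rho)}(\alpha),
\]
which has mean $s(1-1/N)$. Let $B_0$ be a large absolute constant, and put $W:=\{n\in\N:w(n)\ge L^{-B_0}\}$ and $y:=L^{B_0+4}$.

Let $F_0$ be the contribution of $n\notin W$, and let $f_0:=w1_{\N\setminus W}$, so that $\E\,\Phi_{f_0}\le L^{-B_0}$. By Lemma \ref{lem overlap}, and \eqref{BW1} with $h=1$ and $\theta=1/4$,
\[
\operatorname{Var}F_0\ll\sum_z\frac{c_{f_0}(z)}{\sqrt{Q(z)}}\le\Gamma_{N^4}(f_0)+\frac1N\ll L^{-B_0/2+O(1)}\le L^{-2}.
\]

For $n\in W$ let $\Pi(n)$ be the set of primes $p>y$ for which some $m\in W$ satisfies
\[
v_p(m)<v_p(n),\qquad v_{p'}(m)=v_{p'}(n)\ \text{ for all primes }p'>p.
\]
(Valuations are examined one prime at a time in a similar way in \cite{PZ}.) Let $p_1<\dots<p_t$ be these primes, with corresponding integers $m_1,\dots,m_t$. For $i'<i$ we have $v_{p_i}(m_{i'})=v_{p_i}(n)>v_{p_i}(m_i)$. So Lemma \ref{lem chain} applies, and $|\Pi(n)|\le3L^{B_0+1}$.

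Discard the arc $I_n(a/n)$ if some prime of $\Pi(n)$ divides $a$. This depends only on $a$ modulo $n$, since these primes divide $n$. Let $F_1$ and $F_2$ be the contributions of the retained and the discarded arcs with $n\in W$. For each $n$ we discard a proportion at most $|\Pi(n)|/y$, so $\int F_2\ll L^{-3}$.

Suppose that retained arcs belonging to $m$ and $n$ have a common centre. We claim that $m/n\in G_y$. If not, the largest prime $p$ with $v_p(m)\ne v_p(n)$ exceeds $y$, and we may assume that $v_p(m)<v_p(n)$. Then $p\in\Pi(n)$, so the reduced denominator of the centre is divisible by $p^{v_p(n)}$. That denominator divides $m$, a contradiction. Lemma \ref{lem overlap} now gives
\[
\int F_1^2\le\Big(\int F_1+\int F_2\Big)^2+2s\,\Gamma_y(w),
\]
whence $\operatorname{Var}F_1\ll\Gamma_y(w)+L^{-3}$. By Theorem \ref{thm gcd} and the inequalities of Chebyshev and Markov, for each fixed $\tau>0$,
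\begin{equation}\label{deviation}
\mu\{\alpha:|F(\alpha,s,N)-2s|>\tau\}\ll_{s,\tau,C}\cL(L)^C\frac{E(A_N)}{N^3}+\frac1{L^{1+\kappa}}.
\end{equation}

We finish with the sandwiching argument of \cite{ALL}. Let $\gamma\in(0,1)$ and $N_j:=\lfloor(1+\gamma)^j\rfloor$. Since $E(A_N)$ increases with $N$, the hypothesis \eqref{series} makes \eqref{deviation} summable along $N_j$. By the Borel--Cantelli lemma, almost every $\alpha$ has $F(\alpha,s,N_j)\to2s$ for all rational $s$ and $\gamma$. If $j$ is large and $N_j\le N\le N_{j+1}$, then
\[
N_jF\big(\alpha,\tfrac{s}{1+2\gamma},N_j\big)\le NF(\alpha,s,N)\le N_{j+1}F\big(\alpha,(1+2\gamma)s,N_{j+1}\big).
\]
Letting $\gamma\to0$ gives $F(\alpha,s,N)\to2s$ for rational $s$, and then for all $s$ by monotonicity.

The last assertion of the theorem follows by applying the first with a slightly smaller $C$, since $\cL(L)^c\gg_c\lambda^2$ for every $c>0$.
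\end{proof}

\section{Sum-product estimates}\label{sec sum product}

Here we prove Lemma \ref{lem structure}, with $\eps$, $B$, $y$, $Y$ and $\eta$ as fixed before its statement. We use Ruzsa's triangle inequality $|V_1-V_3||V_2|\le|V_1-V_2||V_2-V_3|$, Ruzsa's covering lemma and the Pl\"unnecke--Ruzsa inequalities, all of which are in \cite{TV}. We also need the following theorems of Reiher and Schoen and of Sanders.

\begin{Theorem}[{\cite[Theorem 1.2]{RS}}]\label{thm RS}
If $V\subset\Z$ is finite and non-empty and $E(V)\ge|V|^3/K$, then some $V'\subset V$ satisfies $|V'|\ge\frac12K^{-1/2}|V|$ and $|V'-V'|\ll K^4|V'|$.
\end{Theorem}

\begin{Theorem}[{\cite[Theorem 1.1]{Sa}}]\label{thm Sanders}
If $V\subset\Z$ is finite and non-empty and $|V-V|\le K|V|$, with $K\ge16$, then $2V-2V$ contains a progression
\[
P=\{u_0+x_1u_1+\dots+x_du_d:0\le x_i<N_i\}
\]
with $d\ll(\log K)^6$ and $|P|=N_1\cdots N_d\ge\exp(-O((\log K)^6\log\log K))|V|$.
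\end{Theorem}

Call $V\subset\Z$ \emph{structured} if $|V|\ge N/L$ and $|V-V|\le L^{33}N$. Such a set has $|aV-bV|\le L^{34(a+b)}|V|$ for all $a,b\ge0$. Its progression $P$ from Theorem \ref{thm Sanders} satisfies
\begin{equation}\label{GAP}
d\le\lambda^7,\qquad|P|\ge N\exp(-\lambda^7),\qquad\max_iN_i\ge U:=\lceil\exp\sqrt L\rceil.
\end{equation}
The losses in \eqref{GAP} exceed any power of $L$. In the next two lemmas we pass to long sums and then take roots, which brings them down to $L^{O(1)}$. For the use of iterated sums of dilates, compare \cite{KL,Bu}.

\begin{Lemma}\label{lem dilates}
Let $V,V'$ be structured, and put $t(z):=|z\cdot V\cap V'|/N$. For all positive rationals $z,z'$,
\[
t(z)t(z')\le\frac{L^{O(1)}}{\min(H(z/z'),U)}.
\]
\end{Lemma}

\begin{proof}
We first show that
\begin{equation}\label{dilate}
|V-z\cdot V|\ge L^{-O(1)}\min(H(z),U)N.
\end{equation}
Put $W:=2V-2V$ and $W_h:=W+z\cdot W+\dots+z^h\cdot W$. By the rational root theorem, a non-zero integer polynomial vanishing at $z$ has a coefficient of modulus at least $H(z)$. So the sums $\sum_{i=0}^ha_iz^i$, with integers $0\le a_i<\min(H(z),U)$, are distinct. Since $W$ contains an arithmetic progression of length $U$, we get
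\[
|W_h-z^h\cdot V|\ge|W_h|\ge\min(H(z),U)^{h+1}.
\]
On the other hand $W_{h+1}-z^{h+1}\cdot V=W_h-z^{h+1}\cdot(V-W)$. The triangle inequality, applied through $z^h\cdot V$ and $z^{h+1}\cdot V$, gives
\[
|W_{h+1}-z^{h+1}\cdot V|\le|W_h-z^h\cdot V|\,\frac{|V-z\cdot V||3V-3V|}{|V|^2}.
\]
Iterating, taking $h$th roots and letting $h\to\infty$ proves \eqref{dilate}.

We may assume that $t(z)t(z')>0$. The triangle inequality through $z\cdot V\cap V'$ gives
\[
|z\cdot V-V'|\le\frac{|V-V||V'-V'|}{t(z)N}\le\frac{L^{66}N}{t(z)},
\]
and likewise for $z'$. One more application, through $V'$, gives $|z'\cdot V-z\cdot V|\le L^{O(1)}N/(t(z)t(z'))$. Compare this with \eqref{dilate} for $z/z'$.
\end{proof}

\begin{Lemma}\label{lem denominators}
Every structured set $V$ has a subset $V^\circ$ with $|V\setminus V^\circ|\le NL^{-4}$ and the following property. For any range, any $n\in\N$ and $1\le j\le\lambda$, the fractions $z\in\cZ_j$ with $nz\in V^\circ$ have at most $L^{O(1)}\lambda^{O(j)}$ different denominators.
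\end{Lemma}

\begin{proof}
By the covering lemma $V\subset\cX+P-P$, where $|\cX||P|\le|V+P|\le L^{O(1)}N$. So each element of $V$ has the form
\[
m=x_0+x_1u_1+\dots+x_du_d,\qquad x_0\in\cX,\quad|x_i|<N_i\quad(1\le i\le d),
\]
and there are at most $2^dL^{O(1)}N$ tuples $(x_0,\dots,x_d)$. Call an index $i\ge1$ \emph{long} if $N_i\ge\exp(\lambda^{10})$. There is a long index by \eqref{GAP}. Let $g\ge1$ be the greatest common divisor of the $u_i$ with $i$ long, and let $h:=\lceil\lambda^{18}\rceil$.

The set $V$ meets at most $|\cX|(2\exp(\lambda^{10}))^d\le e^h$ classes modulo $g$, so one class contains at least $e^{-h}|V|$ of its elements. Adding those elements to $hV$ shows that
\begin{equation}\label{mod g}
|hV\bmod g|\le e^h\frac{|(h+1)V|}{|V|}\le L^{O(h)}.
\end{equation}

Put $j_0:=\lceil\lambda^8\rceil$. Let $V^\circ$ be the set of $m\in V$ such that $v_p(m)>v_p(g)$ for fewer than $j_0$ primes $p\le y$. To count the other elements, let $q$ be a product of $j_0$ distinct primes up to $y$, so that $q\le\exp(\lambda^{10})$. Fix all the coordinates except the long ones. The condition that $v_p(m)>v_p(g)$ for all $p\mid q$ confines the linear form $\sum_{i\text{ long}}x_iu_i/g$ to at most one class modulo $q$. The coefficients of this form have no common factor, and each variable runs over at least $q$ consecutive integers. So the condition holds for a proportion at most $2^d/q$ of the tuples. Summing over $q$,
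\[
|V\setminus V^\circ|\le4^dL^{O(1)}N\,\frac{(\sum_{p\le y}1/p)^{j_0}}{j_0!}\le NL^{-4}.
\]

Now fix $n$ and $j$. We may assume that $nz\in V^\circ$ for some $z\in\cZ_j$. Then the set $\mathcal{E}$ of primes $p\le y$ with $v_p(n)>v_p(g)$ has at most $j_0+j$ elements. The number
\[
n^*:=\prod_{p\le y,\ p\notin\mathcal{E}}p^{v_p(n)}
\]
divides $g$. Write each denominator under consideration as $k'k''$, where $k''$ is composed of primes in $\mathcal{E}$ and $k'$ of primes outside $\mathcal{E}$. There are at most $(|\mathcal{E}|+1)^j=\lambda^{O(j)}$ values of $k''$, so it remains to bound the set $\cF$ of values of $k'$. Each $k'\in\cF$ is the additive order in $\Z/n^*\Z$ of some $m(k')\in V$, namely a corresponding element $nz$.

We pass to a well-spread subfamily, as in work on sunflowers \cite{ALWZ}. Choose a squarefree $k_0$, with $\omega(k_0)$ maximal, such that $\cF_0:=\{k'\in\cF:k_0\mid k'\}$ has size at least $(2hj)^{-\omega(k_0)}|\cF|$. Then $\omega(k_0)\le j$, and each prime $p\nmid k_0$ divides at most $|\cF_0|/(2hj)$ members of $\cF_0$. Choosing the entries one at a time, we find at least $(|\cF_0|/2)^h$ tuples $(k_1,\dots,k_h)\in\cF_0^h$ for which the numbers $k_i/k_0$ are pairwise coprime.

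For such a tuple, consider the order of $m(k_1)+\dots+m(k_h)$ in $\Z/n^*\Z$. Its part coprime to $k_0$ is exactly $\prod_i(k_i/k_0)$. This product has at most $hj$ prime factors, so it arises from at most $h^{hj}$ tuples. Since $n^*\mid g$, we deduce from \eqref{mod g} that $(|\cF_0|/2)^h\le h^{hj}L^{O(h)}$. Hence $|\cF|\le(2h^2j)^jL^{O(1)}$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem structure}]
Put $K:=L^{1+2\eps}$. If a subset of $A$ has size $\beta N$ and energy at least $N^3/K$, we may apply Theorem \ref{thm RS} to it with parameter $\beta^3K$. This yields a piece of size at least $N/(2\sqrt K)$. Removing such pieces for as long as possible, we obtain a partition $A=A^{(0)}\cup\dots\cup A^{(M)}$ with $E(A^{(0)})<N^3/K$ and
\[
|A^{(i)}|\ge\frac{N}{2\sqrt K},\qquad|A^{(i)}-A^{(i)}|\ll L^6|A^{(i)}|\qquad(1\le i\le M).
\]
In particular $M\le2L^{1/2+\eps}$.

Write $r=\sum_{i=0}^Mr_i$, where $r_i(n):=|(A^{(i)}-n)\cap A|$. For $i\ge1$ consider the integers $n$ with $r_i(n)\ge NL^{-4}$, which include $0$. Let $\cX_i$ be a maximal set of these for which the translates $A^{(i)}-n$ are disjoint. Then $1\le|\cX_i|\le L^4$, and every such $n$ lies in
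\[
V_i:=\cX_i+A^{(i)}-A^{(i)}.
\]
The set $V_i$ is structured, because $|V_i-V_i|\le L^8|2A^{(i)}-2A^{(i)}|\ll L^{32}N$.

For fixed $\sigma\in[\eps,1/4]$ we have
\begin{equation}\label{rankin}
\sum_{z\in G_Y}Q(z)^{-\sigma}=\prod_{p\le Y}\Big(1+\frac{2}{p^\sigma-1}\Big)\le\exp(O_\sigma(Y^{1-\sigma}))=L^{o(1)}.
\end{equation}
Let $C_3$ be a large absolute constant. Call $n\in V_i$ \emph{bad} if $nz\in V_i$ for some $z\in G_Y$ with $L^{C_3}<H(z)\le\exp(L^3)$. There are at most $(4L^3)^Y\le U^{1/2}$ such $z$, and each has $H(z)^{-1}\le L^{-C_3/2}Q(z)^{-1/4}$. Apply Lemma \ref{lem dilates} with $V=V'=V_i$ and $z'=1$, and use \eqref{rankin}. The number of bad elements of $V_i$ is then at most
\[
L^{O(1)}N\big(L^{-C_3/2}+U^{-1/2}\big)\le NL^{-4}.
\]
Let $V_i^*$ be the set $V_i^\circ$ of Lemma \ref{lem denominators} with the bad elements removed, and put $S:=\N\cap\bigcup_{i=1}^MV_i^*$. Part (d) follows at once from Lemma \ref{lem denominators}.

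For (a), note that $r\le r_0+MNL^{-4}$ outside $\bigcup V_i$. By H\"older's inequality on the Fourier side, $\sum_nr(n)r_0(n)\le E(A)^{3/4}E(A^{(0)})^{1/4}$. We removed at most $2NL^{-4}$ elements from each $V_i$, so
\[
\E\,\Phi_{w-f}=\frac1N\sum_{n\in\N\setminus S}w(n)^2\le\eta^{3/4}K^{-1/4}+3ML^{-4}\ll\eta L^{-\eps/4}.
\]

For (b), join $m,n\in S$ by an edge when $m/n\in G_Y$ and $H(m/n)\le N^4$, and take the classes to be the connected components. In a connected set of at most $L$ vertices, all ratios lie in $G_Y$ and have $H\le N^{4L}\le\exp(L^3)$. Two of its elements from the same $V_i^*$ therefore have a ratio with $H\le L^{C_3}$. By \eqref{rankin} with $\sigma=\eps$, there are at most $L^{2C_3\eps+o(1)}$ such ratios. So the connected set has at most
\[
ML^{2C_3\eps+o(1)}\le L^{1/2+(2C_3+2)\eps}
\]
elements. For small $\eps$ this is less than $\lfloor L\rfloor$. A component with more than $L$ vertices would contain a connected set of exactly $\lfloor L\rfloor$ vertices, so the bound holds for every component.

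For (c), we have $c_f(z)\le\sum_{a,b\le M}|z\cdot V_a\cap V_b|/N$. As $M\le L$, it suffices to treat one of these summands, say $t(z)$. Put $g(z):=t(z)\sqrt{Q(z)}$, and let $z'$ maximise $g$ on $\cZ_j$, which we may assume to be non-empty. For $z\in\cZ_j$ let $q:=(Q(z),Q(z'))$. Then
\[
\frac{\sqrt{Q(z)Q(z')}}{q}\le H(z/z')\le y^{2\lambda}\le U,
\]
so Lemma \ref{lem dilates} gives $g(z)^2\le g(z)g(z')\le L^{O(1)}q$. By \eqref{mertens},
\[
\sum_{z\in\cZ_j}\frac{t(z)}{\sqrt{Q(z)}}=\sum_{z\in\cZ_j}\frac{g(z)}{Q(z)}\le L^{O(1)}2^j\sum_{q\mid Q(z')}\frac{q^{-1/2}}{(j-\omega(q))!}.
\]
There are $2^j$ divisors $q$. Since $q\ge x^{\omega(q)}$ and $1/i!\le e^jj^{-i}$ for all $i\ge0$, each summand on the right is at most $(e/\min(j,\sqrt x))^j$. This proves (c).
\end{proof}

\section{The construction}\label{sec construction}

Like the examples of Bourgain \cite[Appendix]{ALL} and of Lachmann and Technau \cite{LT}, the sequence in Theorem \ref{thm sharp} is assembled from widely separated blocks. Each of our blocks is a union of progressions whose common differences form a set $\cD$. Two different GCD sums over $\cD$ arise:
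\[
\Sigma_1(\cD):=\sum_{d,d'\in\cD}Q(d/d')^{-1/2},\qquad\Sigma_2(\cD):=\sum_{d,d'\in\cD}\Xi(d/d'),
\]
where
\[
\Xi(z):=Q(z)^{-1/2}\prod_p\Big(1+|v_p(z)|\frac{p-1}{p+1}\Big).
\]
The first governs the energy of the block, and the second the probability that it produces too many close pairs.

\begin{Lemma}\label{lem D}
For large $M$ there is a non-empty set $\cD\subset\N$ of size at most $M$, contained in an interval $[D,2D]$, with least common multiple $\Lambda\le M^{2M}$, such that
\[
\cL(M)^{2\sqrt2-o(1)}\Sigma_1(\cD)\le\Sigma_2(\cD)\le M^2.
\]
\end{Lemma}

\begin{proof}
Start from an extremal set of size $M$ in Theorem \ref{thm BT}. Call $d,d'$ \emph{close} if $Q(d/d')\le M^2$. In any subset $\cD$, the pairs that are not close contribute at most $|\cD|$ to $\Sigma_1(\cD)$. Split the set according to dyadic intervals. Close pairs lie in intervals whose indices differ by $O(\log M)$. By positive semi-definiteness, the cross sum of two parts is at most the mean of their own sums $\Sigma_1$. So some part has
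\begin{equation}\label{Sigma1}
\Sigma_1(\cD)\ge|\cD|\,\cL(M)^{2\sqrt2-o(1)}.
\end{equation}
The same then holds for some connected component of this part under the relation of closeness. Divide that component by its greatest common divisor, and call the result $\cD$. Its least common multiple divides the product of $Q(d/d')$ over the edges of a spanning tree, so $\Lambda\le M^{2M}$.

Put $Z:=\prod_{p\mid\Lambda}\sum_{v\in\Z}p^{-|v|/2}X(p)^v\ge0$. For $z$ composed of primes dividing $\Lambda$, summing geometric series gives
\[
\E\,ZX(z)=Q(z)^{-1/2},\qquad\E\,Z^2X(z)=\Xi(z)\prod_{p\mid\Lambda}\frac{p+1}{p-1}.
\]
In particular $\Xi(z)\le\Xi(1)=1$, so $\Sigma_2(\cD)\le M^2$. The last product is at most $(\Lambda/\varphi(\Lambda))^2\ll(\log M)^2$. With $\Delta:=\sum_{d\in\cD}X(d)$, Cauchy--Schwarz gives
\[
\Sigma_1(\cD)^2=(\E|\Delta|^2Z)^2\le\E|\Delta|^2\cdot\E|\Delta|^2Z^2\ll|\cD|\,\Sigma_2(\cD)(\log M)^2.
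\]
Now use \eqref{Sigma1}.
\end{proof}

\begin{Lemma}\label{lem block}
For large $N$ there are a set $\cB_N\subset\N$ and a finite union of arcs $U_N$ with
\[
|\cB_N|=o(N),\qquad E(\cB_N)\le\frac{N^3}{L\,\cL(L)^{2-o(1)}},\qquad\mu(U_N)\gg\frac1L,
\]
such that for every $\alpha\in U_N$ at least $4N$ ordered pairs of distinct $b,b'\in\cB_N$ satisfy $\|\alpha(b-b')\|\le1/N$.
\end{Lemma}

\begin{proof}
Apply Lemma \ref{lem D} with $M:=\lfloor\sqrt L\rfloor$, and abbreviate $\Sigma_i(\cD)$ to $\Sigma_i$. Then $\Sigma_1\ge|\cD|$, $\Sigma_2\ge\cL(L)^{2-o(1)}\Sigma_1$ and $\Lambda=N^{o(1)}$. Put
\[
R:=(L\Sigma_2)^{1/3},\qquad T:=\lceil N/R\rceil.
\]
We have $R\le L$ and $|\cD|=o(R)$. Let $\cB_N$ be a union of translates of the progressions $\{d,2d,\dots,2Td\}$, one for each $d\in\cD$. Place them so far apart that different unordered pairs of them have disjoint sumsets. Then $|\cB_N|=2T|\cD|=o(N)$. The equation $(k_1-k_2)d=(k_3-k_4)d'$ has $O(T^2+T^3/H(d/d'))$ solutions with $1\le k_i\le2T$. Hence
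\[
E(\cB_N)\ll T^2|\cD|^2+T^3\Sigma_1\ll N^2+\frac{N^3\Sigma_1}{L\Sigma_2},
\]
which gives the stated bound.

Put $G(q):=\sum_{d\in\cD}(q,d)$, which depends only on $q$ modulo $\Lambda$. Call a reduced fraction $\rho=a/q\in(0,1]$ \emph{admissible} if $q\le TG(q)/(3R)$. Let $I(\rho)$ be the arc of radius $1/(2DTN)$ about it, and let $U_N$ be the union of these arcs. For admissible $a/q$, the number of pairs $(d,k)$ with $d\in\cD$, $1\le k\le T$ and $q\mid kd$ is
\[
\sum_{d\in\cD}\Big\lfloor\frac{T(q,d)}{q}\Big\rfloor\ge3R-|\cD|\ge2R.
\]
For each of them $I(\rho)\subset I_{kd}(\rho)$, in the notation of Lemma \ref{lem overlap} with $\delta=1/N$. Also, at least $2T$ ordered pairs in the progression indexed by $d$ have difference $\pm kd$. So every $\alpha\in U_N$ has at least $4RT\ge4N$ pairs of the required kind.

It remains to bound $\mu(U_N)$. There are $\gg\Lambda^2$ classes $(a_0,q_0)$ modulo $\Lambda$ with $\gcd(a_0,q_0,\Lambda)=1$. By M\"obius inversion, the number of coprime pairs $1\le a\le q\le x$ in any one of them is
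\[
\frac{x^2}{2\Lambda^2}\prod_{p\nmid\Lambda}(1-p^{-2})+O(x\log x).
\]
We take $x=TG(q_0)/(3R)\ge N/(3L^2)$, for which the error is negligible. So there are $\gg(T/R)^2\,\E\,G(q_0)^2$ admissible fractions, where the class is chosen uniformly at random.

The residues of $q_0$ modulo powers of distinct primes are independent. If $i\ge1$ and $p^i\mid\Lambda$, then $p^i\mid q_0$ with probability $p^{1-i}/(p+1)$. Thus for $0\le u\le v\le v_p(\Lambda)$,
\begin{align*}
\E\,(q_0,p^u)(q_0,p^v)&=1+\sum_{i=1}^u(p^{2i}-p^{2i-2})\frac{p^{1-i}}{p+1}+\sum_{i=u+1}^vp^u(p^i-p^{i-1})\frac{p^{1-i}}{p+1}\\
&=p^u\Big(1+(v-u)\frac{p-1}{p+1}\Big).
\end{align*}
Therefore $\E\,G(q_0)^2=\sum_{d,d'}\sqrt{dd'}\,\Xi(d/d')\ge D\Sigma_2$, and
\[
\sum_\rho\mu(I(\rho))\gg\frac{T^2D\Sigma_2}{R^2}\cdot\frac1{DTN}\ge\frac{\Sigma_2}{R^3}=\frac1L.
\]

Each $I(\rho)$ lies in $I_{kd}(\rho)$ for at least $2R$ of the $T|\cD|$ pairs $(d,k)$. So Lemma \ref{lem overlap} gives
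\[
\sum_{\rho\ne\rho'}\mu(I(\rho)\cap I(\rho'))\le\frac{(T|\cD|)^2}{(2R)^2}\cdot\frac4{N^2}\ll\frac{|\cD|^2}{R^4}\le\frac{|\cD|}{L\Sigma_2}=o\Big(\frac1L\Big).
\]
By Bonferroni's inequality, $\mu(U_N)\gg1/L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm sharp}]
Begin with $\{1,\dots,2^{j_0}\}$, where $j_0$ is large. Suppose that $n$ terms have been chosen, with $2^{j-1}\le n<2^j$, and let $g$ be an integer exceeding twice the largest of them. If the block $\cB_{2^j}$ has not yet been used, append $g\cdot\cB_{2^j}$ and write $g_j:=g$. Otherwise append the \emph{filler}
\[
g\cdot\{1,\dots,t\},\qquad t:=\big\lceil n\sqrt{9\psi(n)/2}\,\big\rceil.
\]
Each step adds $o(n)$ terms. Hence $g_j\cdot\cB_{2^j}\subset A_{2^j}$ for all $j>j_0$, and the blocks occupy $o(N)$ of the first $N$ positions.

Consider a solution of $a_1+a_2=a_3+a_4$ in the fillers, and reduce it modulo the common difference of the latest filler involved. We find that either $\{a_1,a_2\}=\{a_3,a_4\}$, or all four terms lie in that filler. A filler begun after $n$ terms has energy $(2t^3+t)/3\sim3n^2\psi(n)t$, and an incomplete last filler in $A_N$ has energy $O(N^3\psi(N)^{3/2})$. Since $\psi$ is slowly varying, the part of $A_N$ made of fillers has energy
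\[
(1+o(1))\sum_{n\le N}3n^2\psi(n)+O(N^2)\sim N^3\psi(N).
\]
By Lemma \ref{lem block} and $C<2$, we have $E(\cB_{2^j})=o(2^{3j}\psi(2^j))$. The fourth root of the energy is an $L^4$ norm, so it is subadditive on disjoint unions. Thus the rest of $A_N$ has energy $o(N^3\psi(N))$, and $E(A_N)\sim N^3\psi(N)$.

We are still free to take the $g_j$ large. Let $\Omega_j:=\{\alpha:g_j\alpha\in U_{2^j}\}$, on which $F(\alpha,1,2^j)\ge4$. For finite unions of arcs $I$ and $I'$ we have $\mu\{\alpha\in I:g\alpha\in I'\}\to\mu(I)\mu(I')$ as $g\to\infty$. So we may choose $g_j$ such that $\Omega_j$ covers a proportion $\gg1/j$ of each of the finitely many sets $\bigcap_{j_1\le i<j}\Omega_i^c$ with $j_0<j_1\le j$. Since $\sum1/j$ diverges, $\bigcap_{i\ge j_1}\Omega_i^c$ is null for every $j_1$. Hence almost every $\alpha$ lies in infinitely many $\Omega_j$.
\end{proof}

\section{Final remarks}

Theorems \ref{thm main} and \ref{thm sharp} do not decide the endpoint $C=2$. Both rest on Theorem \ref{thm BT}, whose exponent is known only up to $o(1)$. To treat the endpoint by this method one would need lower-order terms in that theorem, as well as finer estimates in Lemma \ref{lem structure}(b) and Lemma \ref{lem range}.

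The criterion is sharp as a statement about all sequences with a given energy. It is not a necessary condition for an individual sequence, since \cite{ALT} contains metric poissonian sequences for which even $\sum E(A_N)/N^4$ diverges. The sequences in Theorem \ref{thm sharp} grow very quickly, and we do not know the sharp criterion for sequences of polynomial growth.

\end{document}
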